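\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all,cmtip]{xy}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{theorem}{section} \numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\lin}{\mathfrak{l}}
\begin{document}
\title[Quadruple planes and elliptic K3 surfaces]{Quadruple planes, elliptic K3 surfaces, and the conjecture of Birch and Swinnerton-Dyer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Birch and Swinnerton-Dyer for every elliptic curve of height one over a global function field of genus one, in every characteristic. This was known in characteristic $p\ge 11$. It follows that the Tate conjecture holds for all surfaces over finite fields that have geometric genus at most one and are not of general type. We also prove the Tate conjecture, in every characteristic, for minimal surfaces of general type with $K^2=p_g=1$ and $\chi=2$, and for the squares of the surfaces in both families. The proof attaches to such a surface an elliptic K3 surface, by a construction that is defined over the integers.
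\end{abstract}
\maketitle

\section{Introduction}
Let $E$ be an elliptic curve over the function field of a curve of genus $g$ over a finite field of characteristic $p$. Its \emph{height} $h$ is one twelfth of the degree of its minimal discriminant. The conjecture of Birch and Swinnerton-Dyer for $E$ is equivalent to the Tate conjecture for the associated elliptic surface \cite{TateB, Milne, KT}, and for $h>0$ this surface has geometric genus $p_g=g+h-1$. The conjecture is classical for $h=0$ and for $(g,h)=(0,1)$. Artin and Swinnerton-Dyer \cite{ASD} proved it for $(g,h)=(0,2)$, that is, for elliptic K3 surfaces. This leaves one case of geometric genus one, namely $(g,h)=(1,1)$.

\par Hamacher, Yang, and Zhao \cite{HYZ} treated this case under hypotheses on the characteristic and on the singular fibers. Guo and Yang \cite{GY} then proved the conjecture for all curves with $(g,h)=(1,1)$ when $p\ge 11$. These papers build on Moonen's work in characteristic zero \cite{Moonen} and use period maps to integral models of Shimura varieties. Their methods also apply, again with a restriction on $p$, to the surfaces of general type with $K^2=p_g=1$ studied by Catanese \cite{Catanese}.

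\par Here we remove all restrictions on the characteristic, for both families (Theorems~\ref{thm:BSD} and~\ref{thm:general_type}). We also obtain the Tate conjecture in all codimensions for the square of any of these surfaces. The starting point is that a surface $\mathcal{S}$ in either family is birational to a quadruple cover of the plane, cut out by a pencil of conics whose quadratic parts are constant. The lines contained in the conics of the pencil are parametrized by a surface $\mathcal{Z}$, and the direction of a line fibers $\mathcal{Z}$ in plane cubics. We show that the Jacobian $\mathcal{J}$ of this fibration is a degree-two base change of an elliptic surface $\mathcal{X}$ of height at most two:
\begin{equation}
\xymatrix{
\mathcal{S} \ar@{-->}[dr]_{4:1} & & \mathcal{Z} \ar@{-->}[dl]^{6:1} \ar@{-->}[r]^{9:1} \ar[dr] & \mathcal{J} \ar[r]^{2:1} \ar[d] & \mathcal{X} \ar[d] \\
& \PP^2 & & \PP^1 \ar[r]^{\varphi} & \PP^1 }
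\end{equation}
The degrees shown are those of the general case. The diagram makes the transcendental cohomology of $\mathcal{S}$ a direct summand of that of $\mathcal{X}$, so that the theorem of Artin and Swinnerton-Dyer applies.

\par Passing from the four sheets of a cover to the six pairs of sheets is the trigonal construction of Recillas \cite{Recillas}. Over the complex numbers, the relation between elliptic surfaces with $(g,h)=(1,1)$ and K3 surfaces was investigated in \cite{EGW, GZ}, and a correspondence between the two kinds of surfaces appears in \cite{Periods}. We do not claim the existence of such a complex correspondence as new. What the arithmetic application requires is a construction that survives in small characteristic and for arbitrarily degenerate members of the family. In characteristic two the map $\varphi$ is wildly ramified or inseparable. We therefore obtain $\mathcal{X}$ by flat descent over the integral parameter space, using the Jacobians of plane cubics of Artin, Rodriguez-Villegas, and Tate \cite{ARVT}.

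\par Section~2 collects the properties of transcendental cohomology that we need. In Section~3 we write down the family of plane cubics and descend its Jacobian. In Section~4 we compare the cohomology of $\mathcal{S}$ and $\mathcal{X}$. Section~5 contains the applications to elliptic curves and to surfaces of general type.

\section{Transcendental cohomology of function fields}
Throughout, $\Bbbk$ is an algebraically closed field and $\ell$ is a prime different from its characteristic. By a \emph{surface field} we mean a finitely generated extension $L$ of $\Bbbk$ of transcendence degree two. For a smooth projective model $Y$ of $L$ we put
\begin{equation}
 V(L)=H^2\big(Y,\QQ_\ell(1)\big)\big/\big(\NS(Y)\otimes\QQ_\ell\big).
\end{equation}
This space does not depend on $Y$. It embeds into the direct limit of the groups $H^2(U,\QQ_\ell(1))$ over the dense open subsets $U\subset Y$. It can also be identified with the orthogonal complement of $\NS(Y)$, and the projection onto this complement is induced by an algebraic correspondence.

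\begin{definition}
We call $V(L)$ an \emph{algebraic summand} of $V(L')$ if there are maps $V(L)\to V(L')\to V(L)$, induced by algebraic correspondences with rational coefficients, whose composition is the identity.
\end{definition}

A finite extension $L\subset L'$ is induced by a morphism $f$ between suitable smooth projective models. It gives a pull-back $f^*$ and a trace $f_*$ between $V(L)$ and $V(L')$, which behave as follows:

\begin{lemma}
\label{lem:functorial}
The space $V(L)$ is an algebraic summand of $V(L')$. If $L'/L$ is purely inseparable, then $f^*$ is bijective. If $L'/L$ is Galois with group $\Gamma$, then $f^*$ identifies $V(L)$ with $V(L')^\Gamma$. If $L$ is the function field of a uniruled surface, then $V(L)=0$.
\end{lemma}
\begin{proof}
One always has $f_*f^*=\deg f$. Over a sufficiently small open set, $f$ is a universal homeomorphism in the purely inseparable case and an \'etale $\Gamma$-cover in the Galois case. Hence $f^*f_*$ equals $\deg f$ and $\sum_{\gamma\in\Gamma}\gamma^*$, respectively. The last claim holds because the second cohomology of the product of a curve with $\PP^1$ is spanned by divisors.
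\end{proof}

The next lemma allows us to replace a genus-one fibration by its Jacobian:

\begin{lemma}
\label{lem:AJ}
Let $C$ be a smooth projective curve of genus one over the function field of a curve over $\Bbbk$, let $J$ be its Jacobian, and let $H$ be a line bundle of degree $n>0$ on $C$. The map $a\colon C\to J$ given by $P\mapsto \OO(nP)\otimes H^{-1}$ induces an isomorphism $a^*\colon V(\Bbbk(J))\to V(\Bbbk(C))$ with inverse $n^{-2}a_*$. The inversion of $J$ acts on $V(\Bbbk(J))$ as $-1$.
\end{lemma}
\begin{proof}
Over a dense open subset of the base curve, $a$ extends to a finite flat map between smooth proper families. On geometric fibers it is multiplication by $n$ up to translation, so it is an isomorphism on their $\QQ_\ell$-cohomology. By the Leray spectral sequence, $a^*$ is bijective on the cohomology of the total spaces. Thus $a_*a^*=n^2$ implies $a^*a_*=n^2$. The quotient by the inversion is a ruled surface, so the last claim follows from Lemma~\ref{lem:functorial}.
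\end{proof}

Now suppose that $\Bbbk=\overline{\mathbb{F}}_p$. We say that $L$ has \emph{property} (T) if no eigenvalue of Frobenius on $V(L)$ is a root of unity. This condition does not depend on the finite field over which a model of $L$ is defined. We will use the following known results; see \cite{Ulmer} for an exposition of the first two.

\begin{theorem}
\label{thm:known}
Let $Y$ be a smooth projective geometrically connected surface over a finite field $k$, and let $L$ be the function field of $Y$ over $\overline{k}$.
\begin{enumerate}
\item \textup{(\cite{TateB, Milne})} The field $L$ has property \textup{(T)} if and only if the Tate conjecture holds for $Y$ over every finite extension of $k$. In that case $\operatorname{Br}(Y)$ is finite.
\item \textup{(\cite{TateB, Milne, KT})} If $Y$ is an elliptic surface with a section that satisfies the Tate conjecture, then the full conjecture of Birch and Swinnerton-Dyer holds for its generic fiber.
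\item \textup{(\cite{TateE})} The Tate conjecture holds for abelian surfaces and for products of two curves.
\item \textup{(\cite{ASD})} The Tate conjecture holds for elliptic K3 surfaces with a section. It holds for all K3 surfaces; see \cite{MP, KMP, IIK}.
\item \textup{(\cite{IIK})} If $Y$ is a K3 surface, then the Tate conjecture holds for $Y\times Y$ in every codimension.
\end{enumerate}
\end{theorem}

\section{Pencils of conics and their elliptic surfaces}
\subsection{The lines in a pencil of conics}
We use variables $z=(z_1,z_2)$ and $x=(x_0,x_1,x_2)$.

\begin{definition}
\label{def:admissible}
An \emph{admissible pair} over a ring consists of two polynomials
\begin{equation}
\begin{split}
 F&=F_2(z)+F_1(z;x)+F_0(x),\\
 G&=G_2(z)+G_1(z;x)+G_0(x),
\end{split}
\end{equation}
where $F_2,G_2$ are quadratic forms with invertible resultant, $F_1,G_1$ are bilinear forms, and $F_0,G_0$ are cubic forms.
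\end{definition}

We always set $x_0=1$ when $F$ and $G$ are regarded as equations of conics in the $z$-plane. They are then polynomials of weighted degree at most six, where $x_1,x_2$ have weight two and $z_1,z_2$ have weight three.

\par In this section we work with the universal admissible pair. Let $A$ be the polynomial ring over $\ZZ$ in all the coefficients, with the resultant inverted, and put $B=\operatorname{Spec}A$. The ring $A$ is a regular factorial domain. Let $P$ and $P'$ be two copies of $\PP^1_B$, and let $\theta=(\theta_1,\theta_2)$ be homogeneous coordinates on $P$. The map
\begin{equation}
 \varphi\colon P\longrightarrow P',\qquad \theta\mapsto \big[G_2(\theta):-F_2(\theta)\big],
\end{equation}
is finite and flat of degree two. The conic of the pencil through the point $\theta$ at infinity is
\begin{equation}
 Q_\theta=G_2(\theta)\,F-F_2(\theta)\,G=q_\theta(z)+l_\theta(z;x)+c_\theta(x),
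\end{equation}
where the three terms have degrees two, one, and zero in $z$.

\par Write $F_2=f_0z_1^2+f_1z_1z_2+f_2z_2^2$ and $G_2=g_0z_1^2+g_1z_1z_2+g_2z_2^2$. With $p_{ij}=g_if_j-g_jf_i$, the resultant is $r=p_{02}^2-p_{01}p_{12}$. We set
\begin{equation}
 [\theta,z]=\theta_1z_2-\theta_2z_1,\qquad M=\begin{pmatrix} p_{02}&p_{12}\\-p_{01}&-p_{02}\end{pmatrix}.
\end{equation}

\begin{lemma}
\label{lem:Bezout}
One has $M^2=r\cdot\mathrm{id}$, $\;q_\theta(z)=[\theta,z]\,[M\theta,z]$, and $Q_{M\theta}=r\,Q_\theta$.
\end{lemma}
\begin{proof}
The matrix $M$ has trace zero and determinant $-r$. Expanding $q_\theta$ gives
\[
 q_\theta(z)=[\theta,z]\Big(p_{01}\theta_1z_1+p_{02}(\theta_1z_2+\theta_2z_1)+p_{12}\theta_2z_2\Big),
\]
and the second factor is $[M\theta,z]$. These two identities imply $q_{M\theta}=r\,q_\theta$. Since $F_2$ and $G_2$ are linearly independent, we get $F_2(M\theta)=rF_2(\theta)$ and $G_2(M\theta)=rG_2(\theta)$.
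\end{proof}

Thus $M$ defines an involution $\sigma$ of $P$ with $\varphi\circ\sigma=\varphi$. The conic $Q_\theta$ factors as
\begin{equation}
\label{eqn:factor}
 Q_\theta=\big([\theta,z]-w\big)\big([M\theta,z]-w'\big)
\end{equation}
if and only if the following equations hold with $x_0=1$, the first one identically in $z$:
\begin{align}
\label{eqn:linear}
 w'\,[\theta,z]+w\,[M\theta,z]+l_\theta(z;x)&=0,\\
\label{eqn:cubic}
 x_0\,w\,w'-c_\theta(x)&=0.
\end{align}
Both equations are homogeneous of degree two under simultaneous scaling of $\theta,w,w'$. Hence the left-hand side of Equation~(\ref{eqn:linear}) is a map of vector bundles
\begin{equation}
\label{eqn:bundle}
 \OO_P(1)^{\oplus 2}\oplus\OO_P^{\oplus 3}\longrightarrow \OO_P(2)^{\oplus 2},
\end{equation}
and the left-hand side of Equation~(\ref{eqn:cubic}) is a cubic form on its source with values in $\OO_P(2)$. By Lemma~\ref{lem:Bezout}, the substitution
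\begin{equation}
\label{eqn:sigma}
 \sigma\colon\ (\theta;\,w,\,w',\,x)\ \mapsto\ (M\theta;\,w',\,r\,w,\,x)
\end{equation}
multiplies both equations by $r$. It is an involution that lifts the one on $P$, and it interchanges the two lines in Equation~(\ref{eqn:factor}).

\par Let $U\subset P$ be the open set where the map~(\ref{eqn:bundle}) is surjective and the cubic form does not vanish identically on its kernel. Over $U$ the kernel is a vector bundle $\mathcal{N}$ of rank three, and Equation~(\ref{eqn:cubic}) defines a flat family of plane cubics $\pi\colon\mathcal{C}\to U$ with an action of $\sigma$.

\begin{lemma}
\label{lem:codim}
There is an open set $U'\subset P'$ with $U=\varphi^{-1}(U')$, and the complements of $U$ and $U'$ have codimension at least three. Moreover, $\pi_*\omega_{\mathcal{C}/U}\cong\OO_U(4)$.
\end{lemma}
\begin{proof}
Fix $F_2$, $G_2$, and $\theta$ over an algebraically closed field. The linear map from the remaining coefficients to the pair $(l_\theta,c_\theta)$ is surjective. The image of the map~(\ref{eqn:bundle}) contains the nonzero linear form $[\theta,z]$. So it can fail to be surjective only if $l_\theta(\theta;x)=0$ for all $x$, and this imposes three conditions. If it is surjective, its kernel projects onto a subspace of the $x$-space of dimension at least two. The vanishing of the cubic form then prescribes $c_\theta$ on this subspace, which imposes at least four conditions. This gives the bound on the codimension.

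The set $U$ is stable under $\sigma$. The fiber product $P\times_{P'}P$ has the equation $q_\theta(z)=0$, so by Lemma~\ref{lem:Bezout} the geometric fibers of $\varphi$ are the orbits of $\sigma$. We may therefore take $U'=\varphi(U)$. Finally, $\det\mathcal{N}\cong\OO_U(-2)$, and adjunction gives $\omega_{\mathcal{C}/U}\cong\pi^*\big(\det\mathcal{N}^{-1}\otimes\OO_U(2)\big)$.
\end{proof}

Let $R\subset U$ be the fixed subscheme of $\sigma$. The fibers of $\mathcal{C}$ along $R$ are described as follows:

\begin{lemma}
\label{lem:ramification}
The scheme $R$ is reduced. Over each geometric generic point of $R$, the fiber of $\mathcal{C}$ is smooth, and $\sigma$ acts on its Jacobian as $-1$.
\end{lemma}
\begin{proof}
The scheme $R$ is the Cartier divisor
\[
 p_{01}\theta_1^2+2p_{02}\theta_1\theta_2+p_{12}\theta_2^2=0
\]
in the regular scheme $U$, so it has no embedded points. Since $p_{01}$ and $p_{12}$ are coprime in $A$, every component of $R$ dominates $B$. The discriminant $4r$ is nonzero in the fraction field of $A$. Hence $R$ is reduced.

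At a geometric generic point of $R$ the characteristic is zero, we have $M\theta=\rho\,\theta$ with $\rho^2=r$, and the forms $l_\theta$ and $c_\theta$ are generic. Equation~(\ref{eqn:linear}) says that $x$ lies on the line $l_\theta(\theta;x)=0$ and that $w'+\rho w=m(x)$ for a linear form $m$. With $d=w'-\rho w$, Equation~(\ref{eqn:cubic}) becomes
\[
 x_0\,d^2=x_0\,m(x)^2-4\rho\,c_\theta(x).
\]
The right-hand side is a generic binary cubic form on that line, so this is a smooth cubic in Weierstrass form. After rescaling $\theta$, the map~(\ref{eqn:sigma}) sends $(w,w')$ to $(w'/\rho,\rho w)$. It therefore fixes $x$ and sends $d$ to $-d$.
\end{proof}

\subsection{Descent of the Jacobian}
By a \emph{Weierstrass curve} over a scheme we mean a proper flat family of geometrically integral curves of arithmetic genus one, with a section contained in the smooth locus. Its \emph{Hodge bundle} $\omega$ is the conormal bundle of the section. Local Weierstrass equations that are compatible with given trivializations of $\omega$ differ by substitutions $(X,Y)\mapsto(X+s_2,\,Y+s_1X+s_3)$, where $s_j$ is a local section of $\omega^j$. Consequently, if
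\begin{equation}
\label{eqn:H1}
 H^1(\omega)=H^1(\omega^2)=H^1(\omega^3)=0,
\end{equation}
then there is a global Weierstrass equation with coefficients $a_i\in H^0(\omega^i)$.

\par We use the following result \cite[Thm.~1]{ARVT}: if a family of plane cubics over a scheme is given by a ternary form whose coefficients have no common zero, then its relative $\Pic^0$ is isomorphic, as a group scheme, to the smooth locus of a Weierstrass curve.

\begin{lemma}
\label{lem:Jacobian}
There is a Weierstrass curve $\mathcal{J}\to U$ with smooth locus $\Pic^0_{\mathcal{C}/U}$ and Hodge bundle $\OO_U(4)$. The action of $\sigma$ on $\Pic^0_{\mathcal{C}/U}$ extends to an involution $\sigma_{\mathcal{J}}$ of $\mathcal{J}$.
\end{lemma}
\begin{proof}
The quoted theorem provides $\mathcal{J}$ locally on $U$. Its generic fiber is smooth by Lemma~\ref{lem:ramification}. So the complement of the smooth locus has codimension at least two in the Cohen--Macaulay scheme $\mathcal{J}$. The direct images of the multiples of the zero section can therefore be computed on the smooth locus, and $\mathcal{J}$ is the relative $\operatorname{Proj}$ of their direct sum. It follows that the local models glue and that $\sigma$ extends. The Lie algebra of $\Pic^0_{\mathcal{C}/U}$ is $R^1\pi_*\OO_{\mathcal{C}}$, which is dual to $\pi_*\omega_{\mathcal{C}/U}\cong\OO_U(4)$.
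\end{proof}

We put $\tau=[-1]\circ\sigma_{\mathcal{J}}$. This is again an involution of $\mathcal{J}$ covering $\sigma$. The main result of this section is the following:

\begin{proposition}
\label{prop:descent}
There are binary forms $a_i\in H^0(P',\OO(2i))$, for $i=1,2,3,4,6$, such that the Weierstrass curve
\begin{equation}
\label{eqn:K3}
 \mathcal{X}\colon\quad Y^2+a_1XY+a_3Y=X^3+a_2X^2+a_4X+a_6
\end{equation}
satisfies $\mathcal{J}\cong\mathcal{X}\times_{P'}U$. Under this isomorphism $\tau$ corresponds to $\mathrm{id}\times\sigma$.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:Bezout}, the scheme $W=U\times_{U'}U$ is the sum of two distinct prime divisors in the regular scheme $U\times_BU$. These are the diagonal $\Delta$ and the graph $\Delta_\sigma$ of $\sigma$, and their intersection is $R$. We thus have an exact sequence
\begin{equation}
\label{eqn:glue}
 0\longrightarrow\OO_W\longrightarrow\OO_\Delta\oplus\OO_{\Delta_\sigma}\longrightarrow\OO_R\longrightarrow0.
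\end{equation}
The isomorphisms of Weierstrass curves between the two pull-backs of $\mathcal{J}$ to $W$ are given by changes of Weierstrass coordinates. They are therefore represented by a scheme that is affine over $W$. The identity is a section of this scheme over $\Delta$, and $\tau$ is a section over $\Delta_\sigma$. By Lemma~\ref{lem:ramification}, the two sections agree at the generic points of the reduced scheme $R$, and hence on all of $R$. By~(\ref{eqn:glue}) they glue to an isomorphism over $W$.

Over the generic point of $U'$, the map $\varphi$ is a Galois cover with group $\{1,\sigma\}$, and the cocycle condition amounts to $\tau^2=1$. The triple fiber product is flat over the integral scheme $U'$, so its generic fiber is schematically dense. Hence the cocycle condition holds everywhere. The descent datum preserves the zero section, which is relatively ample, so it is effective. We obtain a Weierstrass curve over $U'$ whose pull-back is $\mathcal{J}$, with $\tau$ acting as stated.

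By Lemma~\ref{lem:codim} we have $\Pic(U')=\Pic(P')=\ZZ$, and likewise for $U$. The Hodge bundle of the descended curve pulls back to $\OO_U(4)$, so it is $\OO_{U'}(2)$. The complement of $U'$ has codimension at least three in the regular scheme $P'$. Therefore
\[
 H^j\big(U',\OO(n)\big)=H^j\big(P',\OO(n)\big)\qquad\text{for } j=0,1 .
\]
The case $j=1$ gives Condition~(\ref{eqn:H1}). The case $j=0$ shows that the coefficients of the resulting global equation extend to $P'$.
\end{proof}

\begin{remark}
In characteristic two, the specialization of $\varphi$ to an admissible pair is inseparable when $f_1=g_1=0$. In that case $\sigma$ acts trivially on $\PP^1$, and $\mathcal{X}$ cannot be obtained as a quotient by $\tau$. This is why we perform the descent before specializing.
\end{remark}

\section{The cohomology of a quadruple plane}
We now fix an admissible pair over $\Bbbk$ and specialize the objects of Section~3, keeping their names. Let $K=\Bbbk(x_1,x_2)$. The conics $F=0$ and $G=0$ have no common point at infinity, so
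\begin{equation}
\label{eqn:L}
 L=K[z_1,z_2]/(F,G)
\end{equation}
has dimension four over $K$. If $L$ is a field, we call it an \emph{admissible field}. The goal of this section is the following result:

\begin{theorem}
\label{thm:main}
Let $L$ be an admissible field. Then either $V(L)=0$, or Equation~(\ref{eqn:K3}) defines an elliptic K3 surface and $V(L)$ is an algebraic summand of $V(\Bbbk(\mathcal{X}))$.
\end{theorem}

Let $\mathcal{P}$ be the set of base points of the pencil over an algebraic closure $\overline{K}$. Since $L$ is a field, the base scheme consists of four reduced points, of two points of length two, or of one point. In the last case $L/K$ is purely inseparable, and $V(L)=V(K)=0$. We assume from now on that $|\mathcal{P}|\in\{2,4\}$.

\subsection{Points and lines}
Let $\mathcal{L}$ be the set of lines over $\overline{K}$ that are contained in a conic of the pencil. These are exactly the lines that meet the base scheme in length two. No line meets it in greater length, because the base scheme is finite. If $\lin\in\mathcal{L}$ has direction $\theta$, then the conic containing it is $Q_\theta$, and this conic factors as in Equation~(\ref{eqn:factor}).

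\par Let $\mathcal{Z}$ be the scheme over $P=\PP^1_\Bbbk$ defined by Equations~(\ref{eqn:linear}) and~(\ref{eqn:cubic}) with $x_0=1$. We conclude that $\mathcal{L}$ is the set of geometric points of the generic fiber $\mathcal{Z}_K$ of the projection from $\mathcal{Z}$ to the $(x_1,x_2)$-plane. The involution $\sigma$ sends a line to the residual line of its conic.

\par If $|\mathcal{P}|=4$, then $\mathcal{L}$ consists of the six lines joining two base points, and $\sigma$ interchanges complementary pairs. If $|\mathcal{P}|=2$, then $\mathcal{L}$ consists of the line $\lin_0$ joining the two points and of the lines $\lin_1,\lin_2$ spanned by the two connected components of the base scheme. The line $\lin_1$ misses the second point, so its residual line contains the second component. Thus $\sigma$ interchanges $\lin_1$ and $\lin_2$ and fixes $\lin_0$.

\par Choose a finite Galois extension $N/K$, with group $\Gamma$, such that $\operatorname{Aut}(\overline{K}/K)$ acts on $\mathcal{P}$ and $\mathcal{L}$ through $\Gamma$. An orbit in either set corresponds to a closed point $\xi$ of a $K$-scheme. By Lemma~\ref{lem:functorial}, the $\Gamma$-equivariant functions from this orbit to $V(N)$ are identified with $V(\kappa(\xi))$, where $\kappa(\xi)$ is the residue field. We obtain
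\begin{equation}
\label{eqn:maps}
\begin{split}
 \operatorname{Map}_\Gamma\big(\mathcal{P},V(N)\big)&=V(L),\\
 \operatorname{Map}_\Gamma\big(\mathcal{L},V(N)\big)&=\bigoplus_{\xi\in\mathcal{Z}_K}V\big(\kappa(\xi)\big).
\end{split}
\end{equation}
We denote by $V^-$ the subspace of the second space on which $\sigma$ acts as $-1$. The next lemma is the form of the trigonal construction \cite{Recillas} that we need:

\begin{lemma}
\label{lem:Recillas}
There are maps $V(L)\to V^-\to V(L)$, induced by algebraic correspondences with rational coefficients, whose composition is the identity.
\end{lemma}
\begin{proof}
For an equivariant function $v$ on $\mathcal{P}$, define $\hat v\in V^-$ by
\[
 \hat v(\lin)=\sum_{b\in\lin}v(b)-\sum_{b\in\sigma(\lin)}v(b),
\]
where $b$ runs over base points, without multiplicities. The sum of all values of $v$ lies in $V(N)^\Gamma=V(K)=0$. In both cases described above one finds, for each $b\in\mathcal{P}$,
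\[
 \sum_{\lin\ni b}\hat v(\lin)=|\mathcal{P}|\,v(b)-\sum_{b'\in\mathcal{P}}v(b')=|\mathcal{P}|\,v(b).
\]
So summing over the lines through a point and dividing by $|\mathcal{P}|$ is a left inverse of $v\mapsto\hat v$. Under the identifications~(\ref{eqn:maps}), both maps are rational linear combinations of compositions of pull-backs, traces, and elements of $\Gamma$.
\end{proof}

\subsection{The components of the surface of lines}
The scheme $\mathcal{Z}$ may be reducible or non-reduced. The following lemma shows that at most one of its components contributes to~(\ref{eqn:maps}). Let $\eta$ be the generic point of $P=\PP^1_\Bbbk$.

\begin{lemma}
\label{lem:components}
Let $\xi$ be a point of $\mathcal{Z}_K$ with $V(\kappa(\xi))\neq0$. Then $\eta\in U$, the cubic $\mathcal{C}_\eta$ is smooth, and $\xi$ is its generic point.
\end{lemma}
\begin{proof}
Suppose first that $\xi$ maps to a closed point of $P$, represented by $\theta\in\Bbbk^2$. If $\theta$ and $M\theta$ are linearly independent, Equation~(\ref{eqn:linear}) shows that $w,w'\in K$, and so $\kappa(\xi)=K$. Otherwise $M\theta=\rho\,\theta$ with $\rho\ne0$. Then $w'=m(x)-\rho w$ for a linear form $m$, and $\kappa(\xi)=K(w)$ with
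\[
 w\big(m(x)-\rho w\big)=c_\theta(x).
\]
Thus $\kappa(\xi)$ is the function field of an irreducible surface of degree at most three in affine three-space. Such a surface is birationally ruled. In both cases $V(\kappa(\xi))=0$, contrary to our assumption.

Hence $\xi$ maps to $\eta$. Since $\mathcal{Z}_K$ is finite, the closure of $\xi$ is an irreducible component of $\mathcal{Z}$, of dimension two. So $\xi$ is the generic point of a one-dimensional component of the fiber $\mathcal{Z}_\eta$. If $\eta\notin U$, then $\mathcal{Z}_\eta$ is cut out of affine four-space by at most two equations, and it has no such component. Therefore $\eta\in U$, and $\mathcal{Z}_\eta$ is an affine part of the plane cubic $\mathcal{C}_\eta$. If this cubic is not smooth, all its geometric components are rational curves. Then $\kappa(\xi)$ is the function field of a uniruled surface, and again $V(\kappa(\xi))=0$.
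\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $V(L)\ne0$. By Lemmas~\ref{lem:Recillas} and~\ref{lem:components}, the cubic $\mathcal{C}_\eta$ is smooth and $V^-$ is the $\sigma$-anti-invariant part of $V(\Bbbk(\mathcal{C}_\eta))$. We apply Lemma~\ref{lem:AJ} with the hyperplane bundle. The substitution~(\ref{eqn:sigma}) is linear in $(w,w',x)$, so $a\circ\sigma=\sigma_{\mathcal{J}}\circ a$. As the inversion acts by $-1$, we obtain
\[
 V^-\cong V\big(\Bbbk(\mathcal{J}_\eta)\big)^{\tau}.
\]
By Proposition~\ref{prop:descent}, the generic fiber of $\mathcal{X}$ is smooth, and $\Bbbk(\mathcal{J}_\eta)$ is the extension of degree two of $\Bbbk(\mathcal{X})$ obtained by base change along $\varphi$.

If $\varphi$ is separable, this extension is Galois with group $\{1,\tau\}$, and $V^-\cong V(\Bbbk(\mathcal{X}))$. If $\varphi$ is inseparable, the extension is purely inseparable. Then $V(\Bbbk(\mathcal{J}_\eta))\cong V(\Bbbk(\mathcal{X}))$, and $V^-$ is the image of the projector $(1+\tau^*)/2$. All these isomorphisms and their inverses are induced by algebraic correspondences. By Lemma~\ref{lem:Recillas}, $V(L)$ is an algebraic summand of $V(\Bbbk(\mathcal{X}))$.

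The discriminant of Equation~(\ref{eqn:K3}) is a nonzero binary form of degree $24$. So the relatively minimal model of $\mathcal{X}$ has height at most two. An elliptic surface over $\PP^1$ of height zero or one with a section is birationally ruled, which is excluded by $V(L)\neq0$. Hence the height is two, and the minimal model is a K3 surface.
\end{proof}

Over finite fields the theorem has the following consequence:

\begin{corollary}
\label{cor:Tate}
Let $\mathcal{S}$ be a smooth projective geometrically connected surface over a finite field $k$, whose function field $L$ over $\overline{k}$ is admissible. Then $L$ has property \textup{(T)}. The Tate conjecture holds for $\mathcal{S}$, and for $\mathcal{S}\times\mathcal{S}$ in every codimension.
\end{corollary}
\begin{proof}
The Tate conjecture descends along finite extensions of $k$, so we may assume that all cycles that occur are defined over $k$. Property (T) follows from Theorem~\ref{thm:main} and from parts (1) and (4) of Theorem~\ref{thm:known}.

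For the square, use the K\"unneth decomposition, and write $H^i$ for the cohomology of $\mathcal{S}$ over $\overline{k}$. Tate classes in $H^1\otimes H^1$ are algebraic by \cite{TateE}. By the hard Lefschetz theorem the same holds for $H^1\otimes H^3$, $H^3\otimes H^1$, and $H^3\otimes H^3$. The summands with a factor $H^0$ or $H^4$ are covered by the Tate conjecture for $\mathcal{S}$. Finally, write $H^2(1)$ as the sum of its algebraic part and $V(L)$. By property (T), the mixed terms in its tensor square contain no nonzero Tate classes. The Tate classes in $V(L)\otimes V(L)$ are algebraic by Theorem~\ref{thm:main} and Theorem~\ref{thm:known}(5).
\end{proof}

\section{Surfaces of geometric genus one}
\subsection{Elliptic curves of height one over a curve of genus one}
We can now prove the result announced in the introduction:

\begin{theorem}
\label{thm:BSD}
Let $k$ be a finite field of arbitrary characteristic, let $D$ be a smooth projective geometrically connected curve of genus one over $k$, and let $E$ be an elliptic curve of height one over $k(D)$. Then
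\[
 \operatorname{ord}_{s=1}L(E,s)=\operatorname{rank}E\big(k(D)\big),
\]
the Tate--Shafarevich group of $E$ is finite, and the leading coefficient of $L(E,s)$ at $s=1$ is given by the formula of Birch and Swinnerton-Dyer. If $\mathcal{S}$ is the associated elliptic surface, then the Tate conjecture holds for $\mathcal{S}$ and for $\mathcal{S}\times\mathcal{S}$.
\end{theorem}
\begin{proof}
By Corollary~\ref{cor:Tate} and Theorem~\ref{thm:known}(2), it suffices to show that the function field of $\mathcal{S}$ over $\Bbbk=\overline{k}$ is admissible. The Hodge bundle of the minimal Weierstrass model has degree one, so it is $\OO_D(o)$ for a point $o$. We take $o$ as the origin of $D$ and choose a Weierstrass equation
\[
 G=z_2^2+\beta_1x_2z_2+\beta_3z_2-x_2^3-\beta_2x_2^2-\beta_4x_2-\beta_6=0
\]
for $D$, with $\beta_i\in\Bbbk$. Condition~(\ref{eqn:H1}) holds on $D$. So $E$ has an equation
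\[
 F=z_1^2+\alpha_1x_1z_1+\alpha_3z_1-x_1^3-\alpha_2x_1^2-\alpha_4x_1-\alpha_6=0
\]
with $\alpha_i\in H^0(D,\OO_D(i\,o))$. Each $\alpha_i$ is a linear combination of those monomials among
\[
 1,\quad x_2,\quad z_2,\quad x_2^2,\quad x_2z_2,\quad x_2^3
\]
that have weight at most $i$. Hence $F$ and $G$ have weighted degree at most six. Their quadratic parts are $F_2=z_1^2+f_1z_1z_2$ and $G_2=z_2^2$, where $f_1$ is the coefficient of $z_2$ in $\alpha_3$. These forms have no common zero. The function field of $\mathcal{S}$ arises from $K$ by two successive quadratic extensions, generated by $z_2$ and $z_1$. It is therefore the field in Equation~(\ref{eqn:L}).
\end{proof}

Theorem~\ref{thm:BSD} supplies the one missing case of the following statement:

\begin{corollary}
The Tate conjecture holds for every smooth projective geometrically connected surface $Y$ over a finite field with $p_g(Y)\le1$ that is not of general type.
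\end{corollary}
\begin{proof}
We check property (T), and we may assume that $Y$ is a minimal surface over $\Bbbk=\overline{\mathbb{F}}_p$. We go through the classification \cite{BM}. Ruled and quasi-elliptic surfaces are uniruled. For Enriques and bielliptic surfaces the Picard number equals the second Betti number. Abelian surfaces and K3 surfaces are covered by Theorem~\ref{thm:known}.

It remains to treat an elliptic fibration $Y\to D$ over a curve of genus $g$. By Lemma~\ref{lem:AJ} it suffices to consider its Jacobian fibration, whose height $h$ equals $\chi(\OO_Y)$; see \cite[Sec.~5.3]{CD}. Since $H^1(D,\OO_D)$ injects into $H^1(Y,\OO_Y)$, we have $h\le 2-g$. If $h=0$, the Jacobian fibration is smooth, its $j$-invariant is constant, and it is dominated by a product of curves. If $g=0$ and $h\in\{1,2\}$, it is a rational surface or a K3 surface. The only other possibility is $(g,h)=(1,1)$, which is Theorem~\ref{thm:BSD}.
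\end{proof}

\subsection{Surfaces of general type with $K^2=p_g=1$}
Over the complex numbers, Catanese \cite{Catanese} showed that the canonical model of such a surface is an intersection of two sextics in $\PP(1,2,2,3,3)$. We include the argument, to make clear that it is independent of the characteristic.

\begin{lemma}
\label{lem:canonical}
Let $\mathcal{S}$ be a minimal surface of general type over $\Bbbk$ with $K_{\mathcal{S}}^2=p_g=1$ and $\chi(\OO_{\mathcal{S}})=2$. Then its function field is admissible.
\end{lemma}
\begin{proof}
We work on the canonical model, where the canonical sheaf $\omega$ is an ample line bundle. Let $s$ be a nonzero section of $\omega$ and $C$ its zero scheme. The line bundle $\vartheta=\omega|_C$ has degree one. So $C$ is an integral Gorenstein curve of arithmetic genus two, and $\vartheta^2=\omega_C$.

By assumption $H^1(\OO)=H^1(\omega)=0$. Consider the sequences
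\[
 0\longrightarrow\omega^{n-1}\longrightarrow\omega^n\longrightarrow\vartheta^n\longrightarrow0 .
\]
For $n=1$ we get $H^0(\vartheta)=0$, and hence $H^1(\vartheta)=0$. For $n=2$ the map $H^1(\omega_C)\to H^2(\omega)$ is bijective, and for $n\ge3$ we have $H^1(\vartheta^n)=0$. By induction $H^1(\omega^n)=0$ for all $n\ge0$. Thus the canonical ring $\mathcal{R}$ satisfies $\mathcal{R}/(s)=\bigoplus_n H^0(C,\vartheta^n)$.

A basis $x_1,x_2$ of $H^0(\omega_C)$ defines a finite flat map $f\colon C\to\PP^1$ of degree two. We have $f_*\OO_C=\OO\oplus\OO(-3)$ and $f_*\vartheta=\OO(-1)^{\oplus2}$. So $\mathcal{R}/(s)$ is free over $\Bbbk[x_1,x_2]$, with a basis $1,z_1,z_2,e$ in degrees $0,3,3,6$. The pairing
\[
 f_*\vartheta\times f_*\vartheta\longrightarrow f_*\omega_C=\OO(1)\oplus\OO(-2)\longrightarrow\omega_{\PP^1}
\]
is perfect by duality for $f$. This means that the coefficients of $e$ in the products $z_iz_j$ form an invertible symmetric matrix. In particular, $s$ and lifts of $x_1,x_2,z_1,z_2$ generate $\mathcal{R}$, and $\mathcal{R}$ is free of rank four over $\Bbbk[s,x_1,x_2]$.

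The quadratic forms in $z_1,z_2$ for which the coefficient of $e$ vanishes form a pencil. This pencil has no base point, since otherwise the matrix above would have rank one. A basis $F_2,G_2$ of it extends to two relations $F,G$ of degree six in $\mathcal{R}$. Setting $s=1$ gives an admissible pair, together with a surjection from $K[z_1,z_2]/(F,G)$ onto the function field of $\mathcal{S}$. Both have dimension four over $K$, so they are equal.
\end{proof}

Lemma~\ref{lem:canonical}, Corollary~\ref{cor:Tate}, and Theorem~\ref{thm:known}(1) together give our last result:

\begin{theorem}
\label{thm:general_type}
Let $\mathcal{S}$ be a geometrically connected minimal surface of general type over a finite field of arbitrary characteristic, with $K_{\mathcal{S}}^2=p_g=1$ and $\chi(\OO_{\mathcal{S}})=2$. Then the Tate conjecture holds for $\mathcal{S}$ and for $\mathcal{S}\times\mathcal{S}$, and the Brauer group of $\mathcal{S}$ is finite.
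\end{theorem}

\begin{thebibliography}{99}
\bibitem{ARVT} M.~Artin, F.~Rodriguez-Villegas, and J.~Tate, \emph{On the Jacobians of plane cubics}, Adv. Math. \textbf{198} (2005), 366--382.
\bibitem{ASD} M.~Artin and H.~P.~F.~Swinnerton-Dyer, \emph{The Shafarevich--Tate conjecture for pencils of elliptic curves on K3 surfaces}, Invent. Math. \textbf{20} (1973), 249--266.
\bibitem{BM} E.~Bombieri and D.~Mumford, \emph{Enriques' classification of surfaces in char.~$p$}, II, in: Complex analysis and algebraic geometry, Iwanami Shoten, 1977, 23--42; III, Invent. Math. \textbf{35} (1976), 197--232.
\bibitem{Catanese} F.~Catanese, \emph{Surfaces with $K^2=p_g=1$ and their period mapping}, in: Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. \textbf{732}, Springer, 1979, 1--29.
\bibitem{CD} F.~Cossec and I.~Dolgachev, \emph{Enriques surfaces I}, Progr. Math. \textbf{76}, Birkh\"auser, 1989.
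\bibitem{EGW} P.~Engel, F.~Greer, and A.~Ward, \emph{Periods of elliptic surfaces with $p_g=q=1$}, Forum Math. Sigma \textbf{12} (2024).
\bibitem{GZ} F.~Greer and Y.~Zhang, \emph{Elliptic-elliptic surfaces and the Hesse pencil}, preprint, 2024.
\bibitem{GY} H.~Guo and Z.~Yang, \emph{The Tate conjecture for surfaces of geometric genus one -- overcoming singularities}, preprint, 2025.
\bibitem{HYZ} P.~Hamacher, Z.~Yang, and X.~Zhao, \emph{On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics}, preprint, 2022.
\bibitem{IIK} K.~Ito, T.~Ito, and T.~Koshikawa, \emph{CM liftings of K3 surfaces over finite fields and their applications to the Tate conjecture}, Forum Math. Sigma \textbf{9} (2021), e29.
\bibitem{KT} K.~Kato and F.~Trihan, \emph{On the conjectures of Birch and Swinnerton-Dyer in characteristic $p>0$}, Invent. Math. \textbf{153} (2003), 537--592.
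\bibitem{KMP} W.~Kim and K.~Madapusi Pera, \emph{2-adic integral canonical models}, Forum Math. Sigma \textbf{4} (2016), e28.
\bibitem{MP} K.~Madapusi Pera, \emph{The Tate conjecture for K3 surfaces in odd characteristic}, Invent. Math. \textbf{201} (2015), 625--668.
\bibitem{Milne} J.~S.~Milne, \emph{On a conjecture of Artin and Tate}, Ann. of Math. (2) \textbf{102} (1975), 517--533.
\bibitem{Moonen} B.~Moonen, \emph{On the Tate and Mumford--Tate conjectures in codimension 1 for varieties with $h^{2,0}=1$}, Duke Math. J. \textbf{166} (2017), 739--799.
\bibitem{Periods} \emph{Periods of elliptic-elliptic surfaces}, preprint, 2026, arXiv:2612.35376.
\bibitem{Recillas} S.~Recillas, \emph{Jacobians of curves with $g^1_4$'s are the Prym's of trigonal curves}, Bol. Soc. Mat. Mexicana (2) \textbf{19} (1974), 9--13.
\bibitem{TateE} J.~Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. \textbf{2} (1966), 134--144.
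\bibitem{TateB} J.~Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki, Exp.~306, 1966.
\bibitem{Ulmer} D.~Ulmer, \emph{Elliptic curves over function fields}, in: Arithmetic of $L$-functions, IAS/Park City Math. Ser. \textbf{18}, Amer. Math. Soc., 2011, 211--280.
\end{thebibliography}
\end{document}
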